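\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Int}{int}

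\title{Index theory and Riesz bases of exponentials on polytopes and convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the index theory of aperiodic point sets to obstruct Riesz bases of exponentials. In every dimension, a polytope (convex or not) with such a basis is equidecomposable with a cube by translations, and a convex body with such a basis is a centrally symmetric polytope with centrally symmetric facets. For polytopes with rational vertices the condition is also sufficient. The proof computes the Hadwiger functionals by semifinite index pairings that factorise along a flag of subspaces.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Few sets $S\subset\R^d$ admit an orthogonal basis of exponentials $e_\lambda(\xi)=e^{2\pi i\langle\lambda,\xi\rangle}$ for $L^2(S)$. The usual substitute is a Riesz basis, which still gives stable and non-redundant sampling of functions with spectrum in $S$. Riesz bases of exponentials exist on finite unions of intervals~\cite{KN}, on bounded sets that multi-tile by a lattice~\cite{GL,Kol} and on zonotopes~\cite{DL}. It is a long-standing problem to decide which domains have one.

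Obstructions are recent. The first set with no such basis was constructed by Kozma, Nitzan and Olevski\u{\i}~\cite{KNO}. In September 2026, Wan~\cite{Wan} and Ortega-Cerd\`a~\cite{OC} settled the cases of the ball and the planar triangle. Their results also cover finite unions of balls and smooth convex domains, respectively. These papers do not give a criterion for polytopes or for general convex bodies.

Much more is known about orthogonal bases. Lev and Matolcsi showed that a convex body with an orthogonal basis of exponentials is a polytope that tiles~\cite{LM}. Lev and Liu showed that all Hadwiger functionals $H_\Phi$ vanish on a polytope with such a basis~\cite{LL2}. Both proofs use that differences of frequencies are zeros of $\widehat{1_S}$. A Riesz basis survives small perturbations of its frequencies, and so it satisfies no identity of this kind.

In this paper we show that the conclusion of Lev and Liu does not depend on orthogonality. For any polytope $S\subset\R^d$, convex or not, we prove in Theorem~\ref{thm:hadwiger} that
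\[
 L^2(S)\text{ has a Riesz basis of exponentials}\quad\Longrightarrow\quad H_\Phi(S)=0\text{ for every flag }\Phi .
\]
The condition on the right says that $S$ can be cut into finitely many polytopes and reassembled into a cube by translations. If the vertices of $S$ are rational then the converse holds as well (Theorem~\ref{thm:rational}). This settles the existence problem for rational polytopes in every dimension. We also prove that a convex body in $\R^d$ with a Riesz basis of exponentials is a centrally symmetric polytope with centrally symmetric facets (Theorem~\ref{thm:convex}). All of these obstructions persist if the exponentials are multiplied by finitely many continuous windows. We do not prove the converse for general irrational polytopes; see Remark~\ref{rem:open}.

Our method comes from the work of Bourne and Mesland on topological phases of aperiodic lattices~\cite{BM}. They attach a groupoid $C^*$-algebra to a Delone set and use the position cocycle to produce automorphism groups and index maps. They measure the indices with semifinite traces, and factorise them into boundary maps along a flag of subspaces. We apply this scheme to the frequency set of a Riesz basis, with the boundaries now lying in Fourier space. The basis produces a projection $Q$ in the algebra of the hull whose distance from the sharp cut-off $1_S(D)$ is less than one. A flag produces a chain of quasi-homomorphisms, one for each codimension. Followed by a trace, this chain vanishes on $Q$ and takes the cut-off to a partial sum of $H_\Phi(S)$.

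The main analytic difficulty is that the hull need not have pure point spectrum, so the chain does not obviously end in the trace-compact operators. We prove that it does by estimating conditional Schatten norms, on which half-space multipliers are bounded by the vector-valued Hilbert transform. Convex bodies need a separate argument, which takes place in a planar section.

The device of translating the domain against a fixed basis appears in~\cite{KNO}. To our understanding, \cite{Wan,OC} already compare the jumps of a sharp cut-off with a continuous family of projections built from the frequency set. We claim no priority for that step, which we prove in the form we need in Section~\ref{sec:hull}. Our description of the Hadwiger functionals by iterated jumps is a version of the flag measures of~\cite{LL1,LL2}.

\subsection*{Outline}
Section~\ref{sec:prelim} collects what we need on polytopes, $K$-theory and transference. In Section~\ref{sec:hull} we pass from a Riesz basis to a projection in the crossed product of the hull. Section~\ref{sec:trace} constructs the semifinite trace attached to a subspace and proves the compactness result. The index map and the vanishing of the Hadwiger functionals are in Section~\ref{sec:factor}. Section~\ref{sec:convex} treats convex bodies and is independent of Sections~\ref{sec:trace} and~\ref{sec:factor}. The geometric consequences are drawn in Section~\ref{sec:applications}.

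\section{Preliminaries on polytopes and index theory}\label{sec:prelim}

Throughout, $d\geq2$. A \emph{polytope} is a finite union of $d$-simplices with disjoint interiors. A \emph{convex body} is a compact convex set with non-empty interior. Inner products are linear in the second variable.

\subsection{Flags and Hadwiger functionals}\label{sec:flags}

\begin{defn}
Let $0\leq k\leq d-1$. A \emph{$k$-flag} $\Phi$ is a chain of linear subspaces $V_k\subset\dots\subset V_d=\R^d$ with $\dim V_j=j$, together with a choice of positive side of $V_{j-1}$ in $V_j$ for $k<j\leq d$. For a convex polytope $S$ we set
\begin{equation}\label{eq:hadwiger}
 H_\Phi(S)=\sum_{F_k\subset\dots\subset F_d=S}\pm\vol_k(F_k).
\end{equation}
The sum is over chains of faces in which the affine hull of $F_j$ is a translate of $V_j$. The sign has one factor $-1$ for each $j$ such that $F_j$ lies on the negative side of $F_{j-1}$. For a general polytope we add the values on its simplices.
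\end{defn}

For $k=0$ the functional vanishes identically, since the two ends of an edge have opposite signs. Every $H_\Phi$ vanishes on cubes.

\begin{thm}[\cite{JT,Sah}]\label{thm:JTS}
A polytope is equidecomposable by translations with a cube if and only if $H_\Phi$ vanishes on it for every $k$-flag $\Phi$ with $1\leq k\leq d-1$.
\end{thm}

Fix a $k$-flag $\Phi$ and write $V=V_k$ and $W=V^\perp$. Choose an orthonormal basis $u_1,\dots,u_d$ such that $V_j$ is spanned by $u_1,\dots,u_j$ for $j\geq k$, and $u_j$ lies on the positive side for $j>k$. The \emph{level} of a hyperplane with normal $n$ is the least $j$ with $\langle n,u_j\rangle\neq0$. If hyperplanes $L_{k+1},\dots,L_d$ have levels $k+1,\dots,d$, then their normals form a basis of $W$.

For $\eps=(\eps_{k+1},\dots,\eps_d)\in\{\pm1\}^{d-k}$, put $\eps_1=\dots=\eps_k=1$ and
\[
 R^\eps_m=\Big\{\sum_{j=1}^d t_j\eps_ju_j\;:\;m^{-j}\leq t_j\leq2m^{-j}\Big\},\qquad m\geq1 .
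\]
A function is \emph{polyhedral} if it lies in the unital algebra generated by the indicators of open half-spaces. If $h$ is polyhedral and $\xi\in\R^d$, then for all large $m$ the function $h$ takes one and the same value on $\xi+R^\eps_m$. We call this value $h^\eps(\xi)$. Indeed, if $H=\{\xi:\langle n,\xi\rangle>a\}$ and $L=\partial H$ has level $j$, then
\begin{equation}\label{eq:halfspace}
 1_H^\eps=\begin{cases}1_H+1_L,&\eps_j\langle n,u_j\rangle>0,\\ 1_H,&\eps_j\langle n,u_j\rangle<0.\end{cases}
\end{equation}
The map $h\mapsto h^\eps$ is an algebra homomorphism, and it kills functions that vanish almost everywhere. We set
\[
 \Delta_\Phi h=\sum_\eps\eps_{k+1}\cdots\eps_d\;h^\eps .
\]

\begin{lemma}\label{lem:jumps}
Let $S$ be a polytope.
\begin{enumerate}
\item Each $1_S^\eps$ is the polyhedral indicator of a bounded set. If $\eps$ and $\eps'$ differ only in the $j$-th entry, then $1^\eps_S-1_S^{\eps'}$ is supported on finitely many hyperplanes of level $j$.
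\item The function $\Delta_\Phi1_S$ is supported on finitely many translates of $V$, each containing a $k$-face of a simplex of $S$. Moreover
\[
 H_\Phi(S)=\sum_{a\in W}\mu_S(a),\qquad\text{where }\ \mu_S(a)=\int_V\Delta_\Phi1_S(a+\eta)\,\mathrm{d}\eta .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{eq:halfspace}. For (2), by additivity we may take $S$ convex. Then $1_S^\eps$ is a product of factors \eqref{eq:halfspace}, one for each facet, and only the facets parallel to $V_{d-1}$ depend on $\eps_d$. Hence the difference in $\eps_d$ is the signed sum of the indicators of those facets, each regularised in the same way within its own hyperplane. The sign is positive when $S$ lies on the positive side. We repeat the argument inside each facet. After $d-k$ steps, $\Delta_\Phi1_S$ is the sum of the terms $\pm1_{F_k}$ over the chains in \eqref{eq:hadwiger}, up to values on the relative boundaries of the $F_k$.
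\end{proof}

\subsection{Projections, traces and quasi-homomorphisms}

Orthogonal projections $P,Q$ satisfy $\|P-Q\|=\max\{\|(1-P)Q\|,\|(1-Q)P\|\}$. This gives the following standard fact.

\begin{lemma}\label{lem:twoproj}
We have $\|P-Q\|<1$ if and only if $P$ maps $\Ran Q$ isomorphically onto $\Ran P$. If $\|P-Q\|\leq c<1$, the inverse of this map has norm at most $(1-c^2)^{-1/2}$. The same holds with $P$ and $Q$ exchanged.
\end{lemma}

Let $\tau$ be a faithful normal semifinite trace on a von Neumann algebra $\calN$, and let $\calK_\calN$ be the closed ideal generated by the projections of finite trace. Every projection $p\in\calK_\calN$ has finite trace, and there is a homomorphism $\tau_*:K_0(\calK_\calN)\to\R$ with $\tau_*[p]=\tau(p)$; see~\cite{KNR}.

We use quasi-homomorphisms~\cite{Cuntz} in the following form.

\begin{lemma}\label{lem:quasi}
Let $b\mapsto b^\pm$ be two $*$-homomorphisms $B\to B'$ whose difference takes values in a closed ideal $J\subset B'$. There is a homomorphism $\partial:K_0(B)\to K_0(J)$ such that
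\[
 \partial[p]=[p^+-p^+p^-]-[p^--p^+p^-]
\]
for every projection $p\in B$ for which $p^+$ and $p^-$ commute.
\end{lemma}
\begin{proof}
The algebra $M=\{(x,y)\in B'\oplus B':x-y\in J\}$ is an extension of $B'$ by $J\oplus0$, split by the diagonal. So $K_0(M)=K_0(J)\oplus K_0(B')$. Let $\partial$ be the first component of the map induced by $b\mapsto(b^+,b^-)$. With $q^\pm=p^\pm-p^+p^-$ we have
\[
 [(p^+,p^-)]=[(p^+p^-,p^+p^-)]+[(q^+,0)]+[(q^-,q^-)]-[(q^-,0)],
\]
which gives the formula.
\end{proof}

\subsection{Transference}

We write $\calS_p$ for the Schatten class on $\ell^2$ and $\|\cdot\|_p$ for its norm.

\begin{thm}[\cite{BGM}]\label{thm:transfer}
There is an absolute constant $\kappa$ with the following property. Let $Z$ be a probability space, $\mathcal{X}$ a closed subspace of $L^2(Z;\calS_{4/3})$, and $(u_s)_{s\in\R}$ a strongly continuous group of isometries of $\mathcal{X}$. Then
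\[
 \Big\|\frac1\pi\int_{1/m<|s|<m}u_s\,\frac{\mathrm{d}s}{s}\Big\|\leq\kappa\qquad\text{for all }m>1 .
\]
\end{thm}

The constant is uniform for the following reason. The space $\calS_{4/3}$ is UMD, so the truncated Hilbert transforms are uniformly bounded on $L^2(\R;\calS_{4/3})$; see~\cite[Chapter~5]{HNVW}. By Fubini's theorem the same bound holds on $L^2(\R;\mathcal{X})$, and the transference principle~\cite{CW} passes it to the group $(u_s)$.

\section{Riesz bases and the hull of the frequency set}\label{sec:hull}

\begin{defn}
Let $S\subset\R^d$ be compact and of positive measure. A \emph{windowed Riesz basis} for $S$ is a Riesz basis of $L^2(S)$ of the form
\[
 \{g_j\,e_{-\lambda}\;:\;1\leq j\leq J,\ \lambda\in\Lambda_j\},\qquad g_j\in C(S),\quad\Lambda_j\subset\R^d .
\]
\end{defn}

The sign of $\lambda$ is only a convention. A Riesz basis of exponentials is the case $J=1$, $g_1=1$. Every translate of $S$ has a windowed Riesz basis with the same sets $\Lambda_j$. Each $\Lambda_j$ is uniformly discrete, since $\|g_j(e_{-\lambda}-e_{-\lambda'})\|$ is bounded below for $\lambda\neq\lambda'$ and is $O(|\lambda-\lambda'|)$.

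\subsection{The crossed product of the hull}

Let $\omega_0=(\Lambda_1,\dots,\Lambda_J)$, viewed as a tuple of point measures, and let $T_x$ denote translation by $-x$. The \emph{hull} $\Omega$ is the weak-$*$ closure of the orbit of $\omega_0$. It is compact and metrizable, and its points are tuples $\omega=(\Lambda^\omega_1,\dots,\Lambda_J^\omega)$ of uniformly discrete sets~\cite[Section~2]{BM}. We fix an ergodic invariant probability measure $\bP$ on $\Omega$ and put
\[
 A=C(\Omega)\rtimes\R^d .
\]

A covariant representation is a pair $(\pi,U)$ with $U_x\pi(f)U_x^*=\pi(f\circ T_x)$. It represents $a\in C_c(\Omega\times\R^d)\subset A$ by $\int\pi(a(\cdot,x))U_x\,\mathrm{d}x$. We write $U_x=e^{2\pi i\langle x,D\rangle}$, so that $h(D)$ is defined for every bounded Borel function $h$. For $h\in C_0(\R^d)$, the operator $h(D)$ represents a fixed element of $A$, which we denote by the same symbol. The products $fh(D)$ with $f\in C(\Omega)$ and $h\in C_c(\R^d)$ span a dense subspace of $A$.

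The regular representation on $L^2(\R^d)$ is given by
\[
 (\pi(f)\psi)(y)=f(T_y\omega_0)\psi(y),\qquad(U_x\psi)(y)=\psi(y+x).
\]
Here $h(D)$ is the Fourier multiplier by $h$. This representation is faithful on $A$, because $\R^d$ is amenable and the orbit of $\omega_0$ is dense.

The position cocycle $(\omega,x)\mapsto x$ generates the automorphisms
\[
 (\beta_ta)(\omega,x)=e^{2\pi i\langle t,x\rangle}a(\omega,x),\qquad t\in\R^d,
\]
and $t\mapsto\beta_t(a)$ is norm continuous for each $a\in A$. In the regular representation, $\beta_t$ is conjugation by a modulation operator, and this conjugation takes $h(D)$ to $h(D+t)$.

\subsection{The projection of a Riesz basis}

For an absolutely continuous probability measure $\rho$ of compact support, let
\[
 h_\rho(\xi)=\int1_S(\xi+t)\,\mathrm{d}\rho(t).
\]
This function is continuous and compactly supported.

\begin{prop}\label{prop:close}
Suppose that $S$ has a windowed Riesz basis. Then there are a projection $Q\in A$ and constants $c<1$, $\delta>0$ such that
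\begin{equation}\label{eq:close}
 \|h_\rho(D)-Q\|\leq c
\end{equation}
in every covariant representation, whenever $\rho$ is supported in $B(0;\delta)$.
\end{prop}
\begin{proof}
A uniformly discrete system of exponentials is a Bessel system in $L^2(S)$; see~\cite[Proposition~2.7]{OU}. Hence a uniformly small change of the windows preserves the Riesz basis property. We may therefore assume that $g_j=\widehat{\phi_j}$ on $S$ with $\phi_j\in C_c(\R^d)$. Define the bounded operator
\[
 I:\bigoplus_j\ell^2(\Lambda_j)\to L^2(\R^d),\qquad I\delta_{j,\lambda}=\phi_j(\cdot-\lambda).
\]
With $P=1_S(D)$, the hypothesis says that $PI$ is an isomorphism onto $\Ran P$. So $I$ is bounded below, and the projection $Q$ onto its range is a continuous function of $II^*$ that vanishes at zero. The operator $II^*$ is the image in the regular representation of
\[
 a(\omega,x)=\sum_j\sum_{\lambda\in\Lambda^\omega_j}\phi_j(-\lambda)\overline{\phi_j(x-\lambda)},\qquad a\in C_c(\Omega\times\R^d).
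\]
Thus $Q\in A$, and $\|P-Q\|<1$ by Lemma~\ref{lem:twoproj}. In the regular representation,
\[
 \|1_S(D+t)-Q\|\leq\|P-Q\|+\|\beta_t(Q)-Q\| .
\]
The right-hand side is at most some $c<1$ for all $|t|<\delta$, if $\delta$ is small. Averaging against $\rho$ gives \eqref{eq:close} in the regular representation. Both terms now belong to $A$, so by faithfulness the inequality holds in $A$ and in all of its representations.
\end{proof}

\begin{remark}\label{rem:limits}
In a given covariant representation, the inequality $\|h(D)-Q\|\leq c$ passes to bounded pointwise limits of sequences of functions $h$, since the operators then converge strongly. It is enough that the functions converge off a null set of the spectral measure of $D$.
\end{remark}

\section{Semifinite traces and compactness}\label{sec:trace}

In this section and the next we fix a $k$-flag $\Phi$ with $1\leq k\leq d-1$, and use the notation of Section~\ref{sec:flags}. We identify $V$ with $\R^k$ through $u_1,\dots,u_k$ and write $C_R=[0,R)^k\subset V$.

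\subsection{The von Neumann algebra of a subspace}

Let $\bP=\int_Y\bP_y\,\mathrm{d}\nu(y)$ be the ergodic decomposition of $\bP$ for the action of $W$. Here $Y$ is the space of $W$-ergodic probability measures on $\Omega$. The group $V$ acts on $Y$ by $\bP_{v\cdot y}=(T_v)_*\bP_y$. This action preserves $\nu$, by uniqueness of the decomposition, and it is ergodic because $\bP$ is.

The spaces $\calH_y=L^2(\Omega,\bP_y)\otimes L^2(V)$ carry the covariant representations
\[
 (\pi(f)\psi)(\omega,v)=f(T_v\omega)\psi(\omega,v),\qquad(U_{v'+w}\psi)(\omega,v)=\psi(T_w\omega,v+v'),
\]
where $v'\in V$ and $w\in W$. They are intertwined by the unitaries
\[
 \Theta_z:\calH_{z\cdot y}\to\calH_y,\qquad(\Theta_z\psi)(\omega,v)=\psi(T_z\omega,v-z),\qquad z\in\Z^k .
\]
Let $\calN$ be the von Neumann algebra of essentially bounded measurable fields $X=(X_y)$ with $X_y\Theta_z=\Theta_zX_{z\cdot y}$ for all $z\in\Z^k$. It contains every $\pi(f)$ and every $h(D)$. For $C\subset V$ we write $1_C$ for multiplication by $1_C(v)$. For any measurable field we put $\|X\|_{\mathrm{HS}}^2=\int\|X_y\|_2^2\,\mathrm{d}\nu(y)$. Define
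\[
 \tau(X)=\int_Y\Tr(1_{C_1}X_y1_{C_1})\,\mathrm{d}\nu(y),\qquad 0\leq X\in\calN .
\]
This is the usual trace per unit volume on random operators. It is normal and faithful, and it is tracial because covariance gives
\[
 \tau(X^*X)=\sum_{z\in\Z^k}\|1_{C_1+z}X1_{C_1}\|_{\mathrm{HS}}^2=\sum_{z\in\Z^k}\|1_{C_1}X1_{C_1-z}\|_{\mathrm{HS}}^2=\tau(XX^*).
\]
To see that it is semifinite, take measurable fields of projections of rank at most $m$ that increase to $1_{C_1}$ as $m\to\infty$, and sum their $\Z^k$-translates.

\begin{lemma}\label{lem:trace}
There is a subgroup $\Gamma\subset W$, depending only on $(\Omega,\bP)$ and $V$, with the following property. If $a\in W$ and $h$ is a bounded Borel function supported in a bounded subset of $a+V$, then $h(D)$ is $\tau$-trace class and
\[
 \tau(h(D))=1_\Gamma(a)\int_Vh(a+\eta)\,\mathrm{d}\eta .
\]
\end{lemma}
\begin{proof}
Let $p_y(a)$ be the projection of $L^2(\Omega,\bP_y)$ onto the $W$-eigenfunctions with eigenvalue $a$. By ergodicity of $\bP_y$, its rank is $0$ or $1$, and the eigenvalues form a group. The rank is a measurable $V$-invariant function of $y$, so it is almost everywhere constant. Hence the set $\Gamma$ of those $a$ for which this constant equals $1$ is a group. Finally $h(D)_y=p_y(a)\otimes h(a+D_V)$, where the second factor is a Fourier multiplier on $L^2(V)$. Its trace per unit volume is the stated integral.
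\end{proof}

\subsection{Conditional Schatten norms}

Let $\calD_0\subset\calN$ be the unital $*$-algebra generated by the $\pi(f)$ and the $h(D)$ with $h$ polyhedral. Let $\calD$ be its norm closure.

Fix $y\in Y$ and $N\geq1$. Operators on $\calH_y$ act entrywise on tuples $g=(g_1,\dots,g_N)\in\calH_y^N$. Such a tuple has a pointwise Gram matrix
\[
 \Gr(g)(\omega)=\big(\langle g_i(\omega,\cdot),g_j(\omega,\cdot)\rangle_{L^2(V)}\big)_{i,j}.
\]
For a linear subspace $W'\subset W$, let $\bE_{W'}$ be the conditional expectation, with respect to $\bP_y$, onto the $W'$-invariant functions. We define
\[
 \|g\|_{W'}=\Big(\int_\Omega\big\|(\bE_{W'}\Gr(g))^{1/2}\big\|_{4/3}^2\,\mathrm{d}\bP_y\Big)^{1/2}.
\]
This lies between the Hilbert norm of $g$ and $N^{1/4}$ times that norm.

\begin{lemma}\label{lem:norms}
\begin{enumerate}
\item For each $G\in\calD_0$ there is a constant $c_G$, independent of $y$, $N$ and $W'$, such that $\|Gg\|_{W'}\leq c_G\|g\|_{W'}$.
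\item If $L$ is a hyperplane with normal $n\in W$, then $\|1_L(D)g\|_{W'+\R n}\leq\|g\|_{W'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bP_{y,\omega}$ be the conditional measures of $\bP_y$ given the $W'$-invariant sets. For almost every $\omega$, the tuple $g$ defines an operator
\[
 \hat g(\omega):\C^N\to L^2(\Omega,\bP_{y,\omega})\otimes L^2(V)
\]
that sends the $i$-th basis vector to $g_i$. It satisfies $\hat g(\omega)^*\hat g(\omega)=\bE_{W'}\Gr(g)(\omega)$. Embed the target spaces measurably and isometrically in $\ell^2$. Then $g\mapsto\hat g$ is a linear isometry of $(\calH_y^N,\|\cdot\|_{W'})$ onto a closed subspace of $L^2(\Omega,\bP_y;\calS_{4/3})$.

For (1) it suffices to treat the generators. We have $\Gr(\pi(f)g)\leq\|f\|_\infty^2\Gr(g)$ as matrices, so $\pi(f)$ has norm at most $\|f\|_\infty$.

Next, $\Gr(U_{v+w}g)=\Gr(g)\circ T_w$, and $\bE_{W'}$ commutes with $T_w$. So every $U_x$ is an isometry. Let $H=\{\langle n,\xi\rangle>a\}$ be any open half-space, let $L=\partial H$, and put $u_s=e^{-2\pi ias}U_{sn}$. By the spectral theorem, as $m\to\infty$,
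\[
 \frac1m\int_0^mu_s\,\mathrm{d}s\to1_L(D),\qquad
 \frac1\pi\int_{1/m<|s|<m}u_s\,\frac{\mathrm{d}s}{s}\to i\sgn(\langle n,D\rangle-a).
\]
The convergence is strong for the Hilbert norm, and hence for $\|\cdot\|_{W'}$. Thus $1_L(D)$ is a contraction, and the second limit has norm at most $\kappa$ by Theorem~\ref{thm:transfer}. Since $2\cdot1_H=1+\sgn(\langle n,\cdot\rangle-a)-1_L$, part (1) follows.

For (2), put $g'=1_L(D)g$. Then $U_{sn}g'=e^{2\pi ias}g'$, so $\Gr(g')$ is invariant under $\R n$. Therefore $\bE_{W'}\Gr(g')$ is invariant under $W'+\R n$, and it equals $\bE_{W'+\R n}\Gr(g')$. This gives $\|g'\|_{W'+\R n}=\|g'\|_{W'}\leq\|g\|_{W'}$.
\end{proof}

\subsection{Products of transverse hyperplanes}

For $k<j\leq d$, let $\calI_j$ be the closed ideal of $\calD$ generated by the projections $1_L(D)$, where $L$ is a hyperplane of level $j$. Let $\calI_0$ be the closed ideal generated by the projections $1_B(D_V)$, where $B$ is a bounded box in $V$. Every function in $C_c(\R^d)$ is a uniform limit of compactly supported polyhedral functions. Hence the image of $A$ lies in $\calI_0$.

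\begin{prop}\label{prop:compact}
We have $\calI_0\cap\calI_{k+1}\cap\dots\cap\calI_d\subset\calK_\calN$.
\end{prop}
\begin{proof}
An intersection of closed ideals in a $C^*$-algebra is the closed span of their product. So it suffices to show that $X\in\calK_\calN$ for
\[
 X=1_{L_d}(D)\,G_d\cdots1_{L_{k+1}}(D)\,G_{k+1}\,1_B(D_V),
\]
where $G_j\in\calD_0$ and $L_j$ has level $j$.

We first bound the singular values of $X_y1_C$, where $C=C_R$ and $R$ is a positive integer. Let $g=(g_1,\dots,g_N)$ be orthonormal in $\calH_y$, and view $g(\omega)$ as an operator $\C^N\to L^2(V)$. On $L^2(V)$, the contraction $1_B(D_V)1_C$ satisfies
\[
 \|1_B(D_V)1_C\|_4^4\leq\|1_B(D_V)1_C\|_2^2=\vol_k(B)R^k .
\]
H\"older's inequality for Schatten norms, applied at each $\omega$, gives
\[
 \|1_B(D_V)1_Cg\|_{\{0\}}\leq\big(\vol_k(B)R^k\big)^{1/4}N^{1/2}.
\]
We now apply the two parts of Lemma~\ref{lem:norms} alternately. Each hyperplane adds its normal to the subspace $W'$, and the normals span $W$. Therefore
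\[
 \|X_y1_Cg\|_W\leq c_1R^{k/4}N^{1/2},
\]
with $c_1$ independent of $y$, $R$ and $N$. Since $\bP_y$ is $W$-ergodic, the left-hand side is the $\calS_{4/3}$-norm of the restriction of $X_y1_C$ to the span of the $g_i$. If this restriction is bounded below by $\eta>0$, then $\eta N^{3/4}\leq c_1R^{k/4}N^{1/2}$. It follows that the spectral projection $q_y$ of $|X_y1_C|$ for $(\eta,\infty)$ satisfies
\begin{equation}\label{eq:rank}
 \operatorname{rank}q_y\leq c_1^4\eta^{-4}R^k,\qquad\|X_y1_C(1-q_y)\|\leq\eta .
\end{equation}

Next let $e\in\calN$ be a projection of finite trace lying under the spectral projection of $|X|$ for $[2\eta,\infty)$. Then $\|e1_C\|_{\mathrm{HS}}^2=\|1_Ce\|_{\mathrm{HS}}^2=R^k\tau(e)$. The numbers $b(z)=\|1_{C_1+z}\,e\,1_{C_1}\|_{\mathrm{HS}}^2$ have sum $\tau(e)$, and by covariance
\[
 \|(1-1_C)e1_C\|_{\mathrm{HS}}^2=\sum_{z\in\Z^k}b(z)\,\#\{z'\in C\cap\Z^k:z'+z\notin C\}=o(R^k).
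\]
Hence $\|[e,1_C]\|_{\mathrm{HS}}=o(R^{k/2})$. Using \eqref{eq:rank}, we obtain
\begin{align*}
 2\eta R^{k/2}\tau(e)^{1/2}&\leq\|Xe1_C\|_{\mathrm{HS}}\leq\|X1_Ce\|_{\mathrm{HS}}+o(R^{k/2})\\
 &\leq\eta R^{k/2}\tau(e)^{1/2}+\|X\|c_1^2\eta^{-2}R^{k/2}+o(R^{k/2}).
\end{align*}
Letting $R\to\infty$ gives $\tau(e)\leq\|X\|^2c_1^4\eta^{-6}$. By semifiniteness, the spectral projection of $|X|$ for $[2\eta,\infty)$ has finite trace. This holds for every $\eta>0$, so $X\in\calK_\calN$.
\end{proof}

\section{Factorisation along a flag}\label{sec:factor}

We now build an index map of codimension $d-k$ out of $d-k$ maps of codimension one. This is the counterpart in Fourier space of the factorisation in~\cite[Section~3]{BM}.

For $k\leq j\leq d$, let $\calB_j$ be the $C^*$-algebra of families $b=(b^\eps)$, indexed by $\eps=(\eps_{k+1},\dots,\eps_j)$, such that
\begin{enumerate}
\item[(a)] $b^\eps\in\calI_0\cap\calI_{j+1}\cap\dots\cap\calI_d$ for every $\eps$;
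\item[(b)] $b^\eps-b^{\eps'}\in\calI_i$ whenever $\eps$ and $\eps'$ differ only in the entry $\eps_i$.
\end{enumerate}
For $j=d$, condition (a) reads $b^\eps\in\calI_0$. For $j=k$ the family is a single operator, and $\calB_k\subset\calK_\calN$ by Proposition~\ref{prop:compact}.

Let $j>k$. Setting $\eps_j=\pm1$ gives two $*$-homomorphisms $b\mapsto b^\pm$ on $\calB_j$. They take values in the algebra of families indexed by $(\eps_{k+1},\dots,\eps_{j-1})$ that satisfy (a), as written for $j$, and (b). This algebra contains $\calB_{j-1}$ as a closed ideal, and $b^+-b^-\in\calB_{j-1}$ by (b). Lemma~\ref{lem:quasi} therefore gives maps $\partial_j$, and we let $\operatorname{Ind}_\Phi$ be the composition
\[
 K_0(\calB_d)\xrightarrow{\partial_d}K_0(\calB_{d-1})\to\cdots\xrightarrow{\partial_{k+1}}K_0(\calB_k)\to K_0(\calK_\calN)\xrightarrow{\tau_*}\R .
\]

\begin{prop}\label{prop:index}
Let $Q\in A$ be a projection, viewed as a constant family in $\calB_d$. Let $S$ be a polytope and put $P_S=(1_S^\eps(D))_\eps$. Then $P_S$ is a projection in $\calB_d$, and
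\[
 \operatorname{Ind}_\Phi[Q]=0,\qquad\operatorname{Ind}_\Phi[P_S]=\sum_{a\in\Gamma}\mu_S(a).
\]
\end{prop}
\begin{proof}
Since $Q^+=Q^-$, Lemma~\ref{lem:quasi} gives $\partial_d[Q]=0$. Lemma~\ref{lem:jumps}(1) shows that $P_S\in\calB_d$.

Suppose that $p\in\calB_j$ is a projection whose entries are functions of $D$. Then $p^+$ and $p^-$ commute. So $\partial_j[p]=[p_1]-[p_2]$, where $p_1,p_2\in\calB_{j-1}$ are projections of the same kind and $p_1-p_2=p^+-p^-$. Starting from $P_S$ and applying this $d-k$ times, we obtain
\[
 \partial_{k+1}\cdots\partial_d[P_S]=\sum_i\pm[p_i],\qquad\sum_i\pm p_i=(\Delta_\Phi1_S)(D),
\]
with projections $p_i\in\calK_\calN$. These have finite trace, so $\operatorname{Ind}_\Phi[P_S]=\tau((\Delta_\Phi1_S)(D))$. Lemmas~\ref{lem:jumps}(2) and~\ref{lem:trace} evaluate this trace.
\end{proof}

\begin{thm}\label{thm:hadwiger}
Let $S\subset\R^d$ be a polytope, not necessarily convex or connected, that has a windowed Riesz basis. Then $H_\Phi(S)=0$ for every flag $\Phi$. In particular, $S$ is equidecomposable with a cube by translations.
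\end{thm}
\begin{proof}
Let $\Phi$ be a $k$-flag with $1\leq k\leq d-1$, and take $Q$ and $c$ from Proposition~\ref{prop:close}. If $\rho_m$ is the uniform measure on $R_m^\eps$, then $h_{\rho_m}\to1_S^\eps$ at every point. By Remark~\ref{rem:limits}, $\|1_S^\eps(D)-Q\|\leq c$ in $\calN$ for every $\eps$. Thus $\|P_S-Q\|<1$ in $\calB_d$, and so $[P_S]=[Q]$ in $K_0(\calB_d)$. Proposition~\ref{prop:index} gives $\sum_{a\in\Gamma}\mu_S(a)=0$.

For $b\in W$, the polytope $S-b$ has a windowed Riesz basis with the same frequency sets. We may therefore use the same $(\Omega,\bP)$ and the same group $\Gamma$. Since $\mu_{S-b}(a)=\mu_S(a+b)$, we obtain
\[
 \sum_{a\in b+\Gamma}\mu_S(a)=0\qquad\text{for every }b\in W .
\]
The function $\mu_S$ has finite support. Summing over the cosets of $\Gamma$ that meet it gives $H_\Phi(S)=0$ by Lemma~\ref{lem:jumps}(2). The last statement is Theorem~\ref{thm:JTS}.
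\end{proof}

\section{Convex bodies with infinitely many extreme points}\label{sec:convex}

The proof of Lemma~\ref{lem:norms} uses that polyhedral multipliers are built from half-spaces, and it does not apply to a general convex body. We instead use a monotonicity argument in a plane, based on a theorem of Klee.

\begin{thm}[\cite{Klee}, Section~4]\label{thm:klee}
Let $p$ be an interior point of a convex body $S\subset\R^d$. If every two-dimensional section of $S$ through $p$ is a polygon, then $S$ is a polytope.
\end{thm}

\subsection{Limits of translates}

Let $S$ be a convex body with a windowed Riesz basis, and take $Q$, $c$ and $\delta$ from Proposition~\ref{prop:close}. We work in the Koopman representation on $L^2(\Omega,\bP)$, where $C(\Omega)$ acts by multiplication and $U_x\psi=\psi\circ T_x$. Write $E(B)=1_B(D)$. The constant function $\mathbf 1$ is a unit vector in $\Ran E(\{0\})$.

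Call a Borel set $B$ \emph{good} if $\|E(B)-Q\|\leq c$. We say that a sequence of sets converges if their indicators converge pointwise. By Remark~\ref{rem:limits}, a limit of good sets is good.

For a unit vector $w$, put
\[
 S^w=\{\xi:\xi+sw\in S\text{ for all small }s>0\}.
\]
Then $\Int S\subset S^w\subset S$, and convexity of $S$ gives
\begin{equation}\label{eq:convex}
 \xi\in S,\quad\eta\in S^w,\quad0<s\leq1\quad\Longrightarrow\quad(1-s)\xi+s\eta\in S^w .
\end{equation}
In particular $S^w$ is convex.

\begin{lemma}\label{lem:good}
For every countable set $\mathcal T\subset B(0;\delta)$ there is a unit vector $w$ such that $S^w-t$ is good for all $t\in\mathcal T$.
\end{lemma}
\begin{proof}
The spectral measure $E$ has the same null sets as some finite measure, and $\partial S$ has Lebesgue measure zero. By Fubini's theorem, $E(\partial S-t)=0$ for almost every $t$. For such $t$ with $|t|<\delta$, let $\rho_m$ be uniform on $B(t;1/m)$. Then $h_{\rho_m}\to1_{S-t}$ off $\partial S-t$, so $S-t$ is good.

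Fix $t\in\mathcal T$. In polar coordinates about $t$, we see that for almost every $w$ there are $s_m\downarrow0$ such that $S-t-s_mw$ is good. A line meets $S$ in an interval, so these sets converge to $S^w-t$. Since $\mathcal T$ is countable, one $w$ works for all $t\in\mathcal T$.
\end{proof}

\subsection{The planar argument}

\begin{thm}\label{thm:polytope}
A convex body with a windowed Riesz basis is a polytope.
\end{thm}
\begin{proof}
Suppose that $S$ is not a polytope. By Theorem~\ref{thm:klee}, there is a plane $\Pi$ meeting $\Int S$ such that $S\cap\Pi$ has infinitely many extreme points. After translating $S$, we may assume that distinct non-zero extreme points $y_m$ of $S\cap\Pi$ converge to $0$. We apply the preceding subsection to this translate.

At most two of the $y_m$ lie on an edge of $S\cap\Pi$ that contains $0$, and we discard them. For the others, the open segment from $0$ to $y_m$ lies in the relative interior of $S\cap\Pi$, and hence in $\Int S$. Put $t_m=2y_m$. Then $t_m\notin S$, because $y_m$ is extreme. All the $t_m$ lie in one open half-plane of $\Pi$, bounded by a supporting line at $0$. After passing to a subsequence, we may assume that their polar angles are monotone and that $|t_m|<\delta$.

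Apply Lemma~\ref{lem:good} with $\mathcal T=\{t_m/l:m,l\geq1\}$, and set
\[
 B_m=S^w-t_m,\qquad C_m=\{\xi:\xi+st_m\in S^w\text{ for all small }s>0\}.
\]
Each $B_m$ is good. As $S^w$ is convex, $C_m$ is the limit of $S^w-t_m/l$ as $l\to\infty$, and so it is good too. We have $0\in C_m$ and $0\notin B_m$.

For fixed $\xi$, the vectors $t$ such that $\xi+st\in S^w$ for all small $s>0$ form a convex cone. The angles of the $t_m$ are monotone, so $\{m:\xi\in C_m\}$ is an interval of integers. Hence $C_m$ converges to a good set $C$, and $0\in C$.

By \eqref{eq:convex} we have $B_m\cap S\subset C_m$. Therefore
\[
 B_m\setminus C\subset\big((S-t_m)\setminus S\big)\cup(C_m\setminus C).
\]
Since $S$ is closed and $t_m\to0$, the right-hand side converges to the empty set. So $E(B_m\setminus C)\to0$ strongly.

By Lemma~\ref{lem:twoproj}, there is a vector $\psi\in\Ran Q$ with $E(C)\psi=\mathbf 1$. By the same lemma, there are vectors $f_m\in\Ran E(B_m)$ with $Qf_m=Q\mathbf 1$ and $\|f_m\|\leq(1-c^2)^{-1/2}$. Then
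\[
 \langle f_m,\psi\rangle=\langle\mathbf 1,\psi\rangle=\langle\mathbf 1,E(C)\psi\rangle=1 .
\]
On the other hand, $E(B_m\cap C)\psi=E(B_m)\mathbf 1=0$, because $0\notin B_m$. Hence
\[
 \langle f_m,\psi\rangle=\langle f_m,E(B_m\setminus C)\psi\rangle\to0,
\]
which is a contradiction.
\end{proof}

\section{Index pairings and the existence of Riesz bases}\label{sec:applications}

\subsection{Convex bodies}

\begin{thm}\label{thm:convex}
Let $S\subset\R^d$ be a convex body with a windowed Riesz basis, for instance a Riesz basis of exponentials. Then $S$ is a centrally symmetric polytope and all its facets are centrally symmetric.
\end{thm}
\begin{proof}
By Theorems~\ref{thm:polytope} and~\ref{thm:hadwiger}, $S$ is a polytope on which every $H_\Phi$ vanishes. The rest is classical~\cite{Murner}, and we recall the argument.

Vanishing for $(d-1)$-flags says that each facet has an opposite facet of the same area. Minkowski's theorem states that a convex polytope is determined up to translation by the normals and areas of its facets~\cite[Section~8.1]{Schneider}. So $-S$ is a translate of $S$, and we may assume that $S=-S$.

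For $d=2$ there is nothing more to prove. Let $d\geq3$, let $F$ be a facet, and let $\Phi$ be a $(d-2)$-flag with $V_{d-1}$ parallel to $F$. Write $\Phi'$ for its restriction to $V_{d-1}$. Then
\[
 0=H_\Phi(S)=\pm\big(H_{\Phi'}(F)-H_{\Phi'}(-F)\big)=\pm2H_{\Phi'}(F).
\]
By Minkowski's theorem in dimension $d-1$, the facet $F$ is centrally symmetric.
\end{proof}

\subsection{Rational polytopes}

A polytope is \emph{rational} if it is a union of simplices with disjoint interiors and vertices in $\mathbb{Q}^d$. It \emph{multi-tiles} by a lattice $\mathcal L$ if $\sum_{l\in\mathcal L}1_S(\cdot-l)$ is almost everywhere constant.

\begin{thm}\label{thm:rational}
For a rational polytope $S\subset\R^d$, convex or not, the following are equivalent.
\begin{enumerate}
\item $L^2(S)$ has a Riesz basis of exponentials.
\item $S$ has a windowed Riesz basis.
\item $H_\Phi(S)=0$ for every flag $\Phi$.
\item $S$ is equidecomposable with a cube by translations.
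\item $S$ multi-tiles by a lattice.
\end{enumerate}
\end{thm}
\begin{proof}
The implication (1)$\Rightarrow$(2) is trivial, (2)$\Rightarrow$(3) is Theorem~\ref{thm:hadwiger}, and (3)$\Leftrightarrow$(4) is Theorem~\ref{thm:JTS}. Every bounded measurable set of positive measure that multi-tiles by a lattice has a Riesz basis of exponentials~\cite{GL,Kol}, which gives (5)$\Rightarrow$(1).

The implication (3)$\Rightarrow$(5) is a case of the criterion in~\cite{LL1}, and we include a proof. Let $\mathcal L$ be a lattice containing the vertices of the simplices of $S$, and put $M=\sum_{l\in\mathcal L}1_S(\cdot-l)$. This function is locally polyhedral, so $\Delta_\Phi M$ is defined. We show by induction on $k$ that, for every $k$-flag, $\Delta_\Phi M$ vanishes almost everywhere on each translate of $V_k$.

We may assume that some $k$-face of a simplex is parallel to $V_k$, so that $V_k\cap\mathcal L$ is a lattice in $V_k$. By Lemma~\ref{lem:jumps}(2), the $\mathcal L$-periodic function $\Delta_\Phi M$ is supported on $V_k+\mathcal L$, and its integral over $V_k/(V_k\cap\mathcal L)$ is $H_\Phi(S)=0$. This proves the case $k=0$. For $k\geq1$, the jumps of $\Delta_\Phi M|_{V_k}$ across hyperplanes of $V_k$ are given almost everywhere by the functions $\Delta_{\Phi'}M$, where $\Phi'$ runs over the $(k-1)$-flags extending $\Phi$. These vanish by induction. So $\Delta_\Phi M|_{V_k}$ is almost everywhere constant, and the constant is zero.

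The case $k=d-1$ says that $M$ itself has no jumps. Hence $M$ is almost everywhere constant.
\end{proof}

\subsection{Examples}

\begin{example}
For $d\geq3$, no simplicial convex polytope has a Riesz basis of exponentials, since its facets are not centrally symmetric. Among the unit balls of $\ell^p$, $1\leq p\leq\infty$, in these dimensions, only the cube has one.
\end{example}

\begin{example}[Flags of every dimension are needed]
Fix $1\leq k_0\leq d-1$ and a simplex $\Sigma$. By the Vandermonde determinant, there are integers $n_1,\dots,n_{d-1}$ such that, for $1\leq k\leq d-1$, the sum $\sum_tn_tt^k$ is non-zero exactly when $k=k_0$. Start with a large cube. If $n_t>0$, adjoin $n_t$ translates of $t\Sigma$ outside it. If $n_t<0$, remove the interiors of $|n_t|$ translates of $t\Sigma$ lying inside it. Choose all these translates disjoint. For each $k$-flag, the resulting polytope $S$ satisfies
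\[
 H_\Phi(S)=\Big(\sum_tn_tt^k\Big)H_\Phi(\Sigma).
\]
No two distinct faces of $\Sigma$ of the same positive dimension are parallel, so $H_\Phi(\Sigma)\neq0$ for some $k_0$-flag. Thus $S$ has no Riesz basis of exponentials, although all its Hadwiger functionals with $k\neq k_0$ vanish.
\end{example}

\begin{remark}[The irrational case]\label{rem:open}
The conclusion of Theorem~\ref{thm:convex} cannot be strengthened to say that $S$ is a zonotope. The $24$-cell in $\R^4$ has triangular $2$-faces, but it tiles by a lattice and so has an orthogonal basis of exponentials.

By~\cite{DL} and~\cite{GL}, the necessary condition in Theorem~\ref{thm:convex} is sufficient for zonotopes and for rational polytopes. The convex bodies that remain undecided are therefore irrational polytopes with centrally symmetric facets that are not zonotopes. These exist only for $d\geq4$, and the $120$-cell is an example. We do not know whether they have Riesz bases of exponentials, nor whether (3) implies (1) in Theorem~\ref{thm:rational} without the rationality assumption.
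\end{remark}

\end{document}
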